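\documentclass[a4paper,12pt]{article}
\usepackage{amsmath, amssymb, amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}

\def\Z{{\mathbb Z}}\def\C{{\mathbb C}}\def\Q{{\mathbb Q}}\def\R{{\mathbb R}}
\def\cd{{\rm cd}}\def\Ker{{\rm Ker}\,}\def\Id{{\rm Id}}\def\NN{{\mathcal N}}
\newcommand{\cj}[2]{{}^{#1}{#2}}

\begin{document}

\title{\bf Artin groups of spherical type up to commensurability}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We complete the classification of Artin groups of spherical type up to commensurability. We also
show that such a group is not isomorphic to the Artin group of any other Coxeter graph, spherical
or not.
\end{abstract}

\noindent
{\bf AMS Subject Classification:} Primary 20F36.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
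\section{Introduction}

A {\it Coxeter graph} $\Gamma$ on a finite set $S$ records a number
$m_{st}=m_{ts}\in\{2,3,\dots,\infty\}$ for each pair of distinct elements $s,t\in S$. The pair is
an edge, with label $m_{st}$, when $m_{st}\ge3$. The {\it Artin group} $G$ of $\Gamma$ is generated
by $S$, with one relation $sts\cdots=tst\cdots$ between alternating words of length $m_{st}$ for
each finite $m_{st}$. Adding the relations $s^2=1$ gives the {\it Coxeter group} $W$. When $W$ is
finite, $\Gamma$ and $G$ are of {\it spherical type}. The connected graphs of spherical type are
$A_n$, $B_n$, $D_n$, $E_6$, $E_7$, $E_8$, $F_4$, $H_3$, $H_4$ and $I_2(p)$. Two groups are
{\it commensurable} if they have isomorphic subgroups of finite index.

Paris \cite{Par} proved that distinct Coxeter graphs of spherical type have non-isomorphic Artin
groups. It has since been shown that these groups are distinguished by their first-order theories
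\cite{CPP} and, for connected graphs, by their finite quotients \cite{GHP}, \cite{HNRSV}. Their
classification up to commensurability was undertaken by Cumplido and Paris \cite{CP}. They reduced
the problem to connected graphs with the same number of vertices, and settled every comparison
involving $A_n$. Soroko \cite{Sor} settled the remaining ones involving $D_4$. Four pairs were left
open (see \cite{CP}, Section 2):
$$
(D_6,E_6)\,,\quad (D_7,E_7)\,,\quad (D_8,E_8)\,,\quad (F_4,H_4)\,.
$$
The method of \cite{CP} and \cite{Sor} needs the abstract commensurator of one of the two groups
modulo its center, and this was not available for these pairs. We show that none of the four is a
commensurable pair, and so obtain the whole classification.

\begin{thm}\label{main}
Let $\Gamma$ and $\Omega$ be Coxeter graphs of spherical type. Their Artin groups are commensurable
if and only if the connected components of $\Gamma$ can be matched bijectively with those of
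$\Omega$ so that any two matched components are equal, or are $A_n$ and $B_n$ for some $n\ge3$, or
both have two vertices.
\end{thm}

Our second result removes the hypothesis on one of the two graphs from the theorem of Paris. It
answers the question raised after Theorem 1.1 in \cite{Par}.

\begin{thm}\label{iso}
Let $\Gamma$ be a Coxeter graph of spherical type and let $\Omega$ be any Coxeter graph. If their
Artin groups are isomorphic, then $\Gamma=\Omega$.
\end{thm}

The case of an affine graph $\Omega$ is contained in \cite{HNRSV}. Theorem \ref{iso} could also be
derived from the recently announced proof of the $K(\pi,1)$ conjecture \cite{OAI}, together with the
theorem of Jankiewicz and Schreve on centers \cite{JS2}. Our proof uses neither.

\bigskip\noindent
{\bf Remark.} We do not obtain the classification up to quasi-isometry. In particular, we do not
know whether the two groups in any of the four pairs above are quasi-isometric.

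\bigskip
Theorem \ref{main} comes from a single invariant. Write $\cd$ for cohomological dimension. We call a
group $G$ with $\cd(G)<\infty$ {\it fibred} if some finite index subgroup of $G$ maps onto a
non-abelian free group with a kernel $K$ such that $\cd(K)<\cd(G)$.

\begin{thm}\label{fibred}
The Artin group of a connected Coxeter graph of spherical type with at least two vertices is fibred
if and only if the graph is none of $E_6$, $E_7$, $E_8$, $H_3$, $H_4$.
\end{thm}

In the discussion of Question 2 in \cite{Bes}, Bestvina suggested that a pure Artin group of
spherical type on $n$ generators should have a subnormal series of length $n$ whose factors are free
of finite rank. Our proof shows that this fails, even virtually and even if infinite ranks are
allowed. It says nothing about longer series.

\begin{corollary}\label{poly}
If $\Gamma$ is $E_n$ ($n=6,7,8$) or $H_n$ ($n=3,4$), then no finite index subgroup of its Artin
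group has a subnormal series of length $n$ with free factors.
\end{corollary}

Section 2 collects the results that we quote. In Section 3 we show that the groups outside types $E$
and $H$ are fibred. Section 4 is the main part of the paper. There we take a homomorphism to a free
group as above and ask which conjugates of the standard generators have a power in its kernel. A
homological argument gives local rules, and these rules are inconsistent in types $E$ and $H$.
Section 5 concerns centers of non-spherical Artin groups, and Section 6 assembles the proofs.

\bigskip\noindent
{\bf Credits.} The right-angled Artin group behind Proposition \ref{key} is the one studied by
Jankiewicz and Schreve \cite{JS1}, and the cycle in its infinite cyclic cover comes from the work of
Bestvina and Brady \cite{BB}. The elliptic curves in Proposition \ref{F4} are those of Arnold's
boundary singularity $F_4$ \cite{Arn}. The representation in Section 5 is the reflection
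representation of the Hecke algebra \cite{CIK}. The proof of Theorem \ref{iso} adapts the use of
roots of central elements in \cite{Par}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Preliminaries}

In Sections 2, 3 and 4, $\Gamma$ is connected and of spherical type, and $n=|S|$. Thus $\Gamma$ is a
tree. We write $\cj{g}{a}=gag^{-1}$. If $m_{st}=3$, the braid relation reads
$\cj{t}{s}=\cj{s^{-1}}{t}$.

For $X\subset S$, let $G_X$ and $W_X$ be the subgroups of $G$ and $W$ generated by $X$. Let
$\Delta_X\in G_X$ be the element spelled by any reduced expression of the longest element of $W_X$,
and put $z_X=\Delta_X^2$. The following facts are in \cite{BS} and \cite{Del}. The element $z_X$ is
central in $G_X$. Conjugation by $\Delta_X$ reverses the path $X$ if $X$ has type $A_k$ or $I_2(p)$
with $p$ odd, and it is trivial on $G_X$ if $X$ has type $H_3$. The center $Z(G)$ is infinite cyclic,
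generated by $\Delta_S$ or by $z_S$. The product $\pi$ of the elements of $S$, in any order, has a
non-trivial power in $Z(G)$, and $\pi$ is not central if $n\ge2$.

The {\it pure Artin group} $P$ is the kernel of $G\to W$. Let $M$ be the complement in $\C^n$ of the
complexified reflecting hyperplanes of $W$. Then $W$ acts freely on $M$, we have $\pi_1(M/W)=G$ and
$\pi_1(M)=P$ \cite{Bri1}, and $M$ is aspherical \cite{Del}. In particular $G$ is torsion free.

\begin{thm}[Paris \cite{Par}, Propositions 3.1 and 4.2]\label{paris}
(1) $\cd(G)=n$.

(2) If $G$ is the product of two subgroups which commute with each other, then one of them lies in
$Z(G)$.
\end{thm}

\begin{thm}[Cumplido--Paris \cite{CP}, Soroko \cite{Sor}]\label{known}
(1) Two Artin groups of spherical type are commensurable if and only if the components of their
graphs can be matched so that matched components have commensurable Artin groups. Matched components
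then have the same number of vertices.

(2) The Artin groups of types $A_n$ and $B_n$ are commensurable, and so are those of types $A_2$ and
$I_2(p)$.

(3) The Artin group of type $A_n$ is not commensurable with that of type $D_n$ ($n\ge4$), $E_n$
($n=6,7,8$), $F_4$ ($n=4$) or $H_n$ ($n=3,4$). The Artin group of type $D_4$ is not commensurable
with that of type $F_4$ or $H_4$.
\end{thm}

A {\it tube} is a non-empty subset of $S$ which spans a connected subgraph. Two tubes $X,Y$ are
{\it compatible} if one contains the other, or if they are disjoint and no edge joins them. In
either case $z_X$ and $z_Y$ commute. For a tube $X$, let $\NN(X)$ be the simplicial complex whose
vertices are the tubes strictly contained in $X$ and whose simplices are the sets of pairwise
compatible vertices.

\begin{thm}[Carr--Devadoss \cite{CD}]\label{sphere}
If $|X|\ge2$, then $\NN(X)$ is the boundary of a simplicial polytope of dimension $|X|-1$. Hence the
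link of a simplex with $k$ vertices is a sphere of dimension $|X|-2-k$, which is empty when
$k=|X|-1$.
\end{thm}

\begin{lemma}\label{indep}
The classes of the elements $z_X$, where $X$ ranges over all tubes, are linearly independent in
$H_1(P;\Q)$.
\end{lemma}

\begin{proof}
Winding numbers around the hyperplanes identify $H_1(P;\Q)$ with the vector space having the
reflections of $W$ as a basis. The class of $z_X$ is the sum of the reflections of $W_X$. Order a
tube $X$ as $s_1,\dots,s_k$ so that every initial segment is a tube. The reflection
$s_k\cdots s_2s_1s_2\cdots s_k$ has a root with support $X$, so it lies in $W_Y$ if and only if
$X\subset Y$. The coefficients of these reflections in the classes of the $z_Y$ therefore form a
unitriangular matrix.
\end{proof}

\begin{lemma}\label{average}
Let $V$ be a finite index normal subgroup of a group $C$, let $N$ be a positive multiple of the
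index, and let $\chi:V\to\Z$ be a homomorphism. For $a\in C$, let $\tilde\chi(a)$ be the average of
the numbers $\chi(\cj{g}{a}^N)$, $g\in C/V$. Then $\tilde\chi:C\to\Q$ is a homomorphism.
\end{lemma}

\begin{proof}
It is the composite of $\chi$ with the transfer, multiplied by $N/[C:V]$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The invariant}

We use the standard properties of $\cd$ (see \cite{Bro}, Chapter VIII). It does not increase on
passing to a subgroup, it is subadditive in extensions, and, when finite, it is unchanged on passing
to a subgroup of finite index. Moreover, a finite index subgroup of a non-abelian free group is
non-abelian and free. So the homomorphism in the definition of a fibred group can be restricted to
any smaller subgroup of finite index, and we get the following.

\begin{prop}\label{inv}
Among groups of finite cohomological dimension, being fibred is a commensurability invariant.\qed
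\end{prop}

The next statement is classical in substance (see \cite{Bri2}).

\begin{prop}\label{ABD}
If $n\ge2$ and $\Gamma$ is $A_n$, $B_n$, $D_n$ or $I_2(p)$, then $G$ is fibred.
\end{prop}

\begin{proof}
In type $A_n$, $P$ is the pure braid group on $n+1$ strands. Forgetting a strand has free kernel
\cite{FN}, and the pure braid group on three strands is the product of $\Z$ and a free group of rank
two. So $P$ maps onto this free group, and the kernel is an iterated extension of $n-1$ free groups.
Types $B_n$ and $I_2(p)$ follow from Theorem \ref{known}(2). The Artin group of type $D_n$ maps onto
that of type $A_{n-1}$ with free kernel \cite{PV}, \cite{CrP}. Composing with the map just
constructed gives a kernel of cohomological dimension at most $1+(n-2)$.
\end{proof}

Type $F_4$ is also discussed in \cite{Bri2}. We do not rely on that discussion, and prove directly
what we need.

\begin{prop}\label{F4}
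If $\Gamma=F_4$, then $G$ is fibred.
\end{prop}

\begin{proof}
The reflecting hyperplanes are $x_i=0$, $x_i=\pm x_j$ and $x_1\pm x_2\pm x_3\pm x_4=0$. Let
$W'\subset W$ be the group of signed permutations of the coordinates. Then $M/W'$ is aspherical, and
its fundamental group $U$ has finite index in $G$. The elementary symmetric functions
$\sigma_1,\dots,\sigma_4$ of $x_1^2,\dots,x_4^2$ identify $\C^4/W'$ with $\C^4$. Put
\begin{align*}
R(y)&=y^3-\sigma_2y^2+(\sigma_1\sigma_3-4\sigma_4)y-(\sigma_1^2\sigma_4+\sigma_3^2-4\sigma_2\sigma_4)\,,\\
\ell(y)&=\tfrac12\sigma_1y-\sigma_3\,,\qquad f=\sigma_2-\tfrac14\sigma_1^2\,.
\end{align*}
The polynomial $R$ is the resolvent cubic. Its roots are the three sums $x_i^2x_j^2+x_k^2x_l^2$,
whose differences are the products $(x_i^2-x_l^2)(x_j^2-x_k^2)$. Expansion gives
$$
R(y)+\ell(y)^2=(y^2-4\sigma_4)(y-f)\,,\qquad
16(f^2-4\sigma_4)=\prod(x_1\pm x_2\pm x_3\pm x_4)\,.
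$$
Thus $x\in M$ if and only if both $R$ and $R+\ell^2$ have simple roots.

Conversely, take a monic cubic $R$, a polynomial $\ell$ of degree at most one, and a root $f$ of
$R+\ell^2$. There is a unique translation of $y$ after which the other two roots of $R+\ell^2$ have
sum zero. After this translation, the triple $(R,\ell,f)$ is given by the formulas above for a unique
$(\sigma_1,\dots,\sigma_4)$. Hence $M/W'$ is the space of triples $(R,\ell,f)$ up to translation,
where $R$ and $R+\ell^2$ have simple roots. Normalize the translation so that the roots of $R$ have
sum zero. We get a projection $(R,\ell,f)\mapsto R$ onto the regular orbit space $B$ of type $A_2$.

For $R\in B$, consider the elliptic curve $E_R:w^2=-R(y)$, with origin $O$ at infinity. The line
$w=\ell(y)$ meets $E_R$ in three distinct points different from $O$ whose sum is $O$, and $f$ singles
out one of them. Every such triple of points lies on a unique line of this form. So the fibre $\Phi$
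over $R$ is described entirely in terms of the group $E_R$. As a family of real Lie groups, $(E_R)$
is locally trivial over $B$. Therefore $M/W'\to B$ is a fibre bundle.

The fibre $\Phi$ is connected, being a quotient of the complement of finitely many curves in
$E_R\times E_R$. It is a smooth affine surface, being a three-sheeted cover of the complement of a
curve in the plane of all $\ell$. So it has the homotopy type of a complex of dimension at most two
\cite{AF}. As $M/W'$ and $B$ are aspherical, so is $\Phi$, and we have an exact sequence
$$
1\to\pi_1(\Phi)\to U\to\pi_1(B)\to1\,,\qquad \cd(\pi_1(\Phi))\le2\,.
$$
The preimage in $U$ of the pure braid group on three strands maps onto a free group of rank two. The
kernel is an extension of $\Z$ by $\pi_1(\Phi)$, so its cohomological dimension is at most three.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
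\section{Types $E$ and $H$}

Throughout this section $n\ge2$, $U$ is a finite index subgroup of $G$, and $\varphi:U\to F$ is a
homomorphism to a free group such that
\begin{equation}\label{hyp}
\cd(\Ker\varphi)<n\qquad\text{and}\qquad Z(G)\cap U\subset\Ker\varphi\,.
\end{equation}
Our goal is the following.

\begin{thm}\label{obstruction}
If such a homomorphism exists, then $\Gamma$ is none of $E_6$, $E_7$, $E_8$, $H_3$, $H_4$.
\end{thm}

After shrinking $U$, we assume that it is normal in $G$ and contained in $P$. Let $N=[G:U]$, and put
$\bar a=\varphi(a^N)$ for $a\in G$. We call $a$ {\it horizontal} if $\bar a=1$, and {\it vertical}
otherwise. The {\it direction} $[a]$ of a vertical element is the maximal cyclic subgroup of $F$
containing $\bar a$. The same terms are applied to a tube $X$ through the element $z_X$. We call $X$
{\it large} if $\varphi(G_X\cap U)$ is non-abelian, and {\it small} otherwise.

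In a free group, the centralizer of a non-trivial element is the maximal cyclic subgroup containing
it. This gives three rules, which we use constantly.

\smallskip
$\bullet$ Commuting vertical elements have the same direction.

\smallskip
$\bullet$ If $X$ is large, every element centralizing $G_X$ is horizontal. In particular, large tubes
are horizontal and vertical tubes are small.

\smallskip
$\bullet$ If $X$ is small, all vertical elements of $G_X$ have the same direction.

\smallskip
A {\it frame} is a conjugate $\cj{g}{S}$ of $S$, with the Coxeter graph and the tubes transported
from $S$. The homomorphism $u\mapsto\varphi(\cj{g}{u})$ also satisfies (\ref{hyp}). Hence every
statement proved below for $S$ holds in every frame. Passing to the frame $\cj{g}{S}$ with $g\in G_X$
changes neither $G_X$ nor $z_X$.

The hypothesis on $\cd(\Ker\varphi)$ is used only in the next proposition.

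\begin{prop}\label{key}
Let $X$ be a large tube, or let $X=S$. Let $\tau$ be a simplex of $\NN(X)$, possibly empty, all of
whose vertices are horizontal. Then the link of $\tau$ contains two vertical vertices with different
directions. In particular, $S$ is large, and every maximal simplex of $\NN(X)$ has a vertical vertex.
\end{prop}

\begin{proof}
Enlarging $\tau$ shrinks its link $L$, so we may assume that all vertices of $L$ are vertical.
Suppose that they all have the same direction. This includes the case where $L$ is empty.

Let $k=|X|$, and choose tubes $X=X_k\subset X_{k+1}\subset\dots\subset X_n=S$ with $|X_i|=i$. They are
horizontal, either because they are large or by (\ref{hyp}). Put
$\tau^+=\tau\cup\{X_k,\dots,X_n\}$. By Theorem \ref{sphere}, $L$ is a sphere, and for each maximal
simplex $\sigma$ of $L$ the set $\sigma\cup\tau^+$ consists of $n$ pairwise compatible tubes. Let
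$\sum\varepsilon_\sigma\sigma$, with $\varepsilon_\sigma=\pm1$, be a fundamental cycle of $L$ in
reduced homology. If $L$ is empty, this is the empty simplex.

Let $\mathcal Y$ be the union of $\tau^+$ and the vertex set of $L$. For each $Y\in\mathcal Y$ we can
choose a non-trivial power $x_Y\in U$ of $z_Y$, so that $\varphi(x_Y)=1$ for $Y\in\tau^+$ and
$\varphi(x_Y)=c$ for $Y\in L$, where $c\in F$ does not depend on $Y$. In the torus
$(S^1)^{\mathcal Y}$ with its product cell structure, let $T$ be the union of the coordinate subtori
indexed by the sets $\sigma\cup\tau^+$. Since compatible tubes give commuting elements, there is a
homomorphism $\theta:\pi_1(T)\to U$ sending the circle $Y$ to $x_Y$. Let $\chi:\pi_1(T)\to\Z$ send the
circles of $\tau^+$ to $0$ and those of $L$ to $1$, and let $T'$ be the cover of $T$ associated to
$\Ker\chi$. Then $\theta(\Ker\chi)\subset\Ker\varphi$.

Denote by $e_\sigma$ the standard lift to $T'$ of the cell indexed by $\sigma\cup\tau^+$. If $L$ is
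not empty and $t$ generates the deck group, the cellular boundary of $e_\sigma$ is
$(t-1)e_{\partial\sigma}$, where $\partial$ is the augmented simplicial boundary. So
$\sum\varepsilon_\sigma e_\sigma$ is an $n$-cycle of $T'$. This also holds if $L$ is empty, since
$T'=T$ is then an $n$-torus. The image of this cycle in $H_n(U;\Q)$ comes from
$H_n(\Ker\varphi;\Q)=0$, so it vanishes. Mapping $U$ to the abelianization of $P$, we obtain
$$
\sum_\sigma\varepsilon_\sigma\bigwedge_{Y\in\sigma\cup\tau^+}x_Y=0
\qquad\text{in }\ {\textstyle\bigwedge^n}H_1(P;\Q)\,.
$$
By Lemma \ref{indep}, the terms of this sum are linearly independent. This is a contradiction.
\end{proof}

We now draw consequences for tubes with two, three and four elements.

\begin{lemma}\label{two}
Let $s,t$ be adjacent vertices of $\Gamma$.

(1) The tube $\{s,t\}$ is large if and only if $s$ and $t$ are both vertical. In that case
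$[s]\ne[t]$.

(2) If $m_{st}=3$ and $t$ is horizontal, then $s$ and $\cj{t}{s}$ are not both vertical.
\end{lemma}

\begin{proof}
(1) If $\{s,t\}$ is large, apply Proposition \ref{key} to it with $\tau=\emptyset$. Now suppose that
$s,t$ are vertical and $\{s,t\}$ is small, so that $[s]=[t]$. Since $\Gamma$ is a tree, every tube is
compatible with $\{s\}$ or with $\{t\}$. So every vertical tube has direction $[s]$. This contradicts
Proposition \ref{key} for $X=S$.

(2) By (1), $\{s,t\}$ is small. In the frame $\cj{s^{-1}}{S}$ this tube becomes $\{s,\cj{t}{s}\}$,
and it generates the same subgroup. Apply (1) in that frame.
\end{proof}

\begin{lemma}\label{three}
Let $X=\{s,t,u\}$ be a large tube whose middle vertex $t$ is horizontal. Put $\alpha=\{s,t\}$ and
$\beta=\{t,u\}$.

(1) The tubes $\alpha$ and $\beta$ are vertical with different directions, and exactly one of $s,u$
is vertical.

(2) If $m_{st}=3$, then exactly one of $s,\cj{t}{s}$ is vertical, and exactly one of $u,\cj{t}{u}$ is
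vertical.
\end{lemma}

\begin{proof}
(1) The complex $\NN(X)$ is the pentagon with consecutive vertices
$\{s\},\alpha,\{t\},\beta,\{u\}$. Proposition \ref{key}, applied to the vertex $\{t\}$, gives the first
assertion. Applied to the edge joining $\{s\}$ and $\{u\}$, it shows that one of $s,u$ is vertical. If
both were, we would have $[\alpha]=[s]=[u]=[\beta]$.

(2) By (1) in the frames $S$ and $\cj{t}{S}$, it suffices to prove the assertion about $s$. By Lemma
\ref{two}(2), we only have to exclude that $t$, $s$, $\cj{t}{s}$ are all horizontal. Suppose that they
are.

Let $g_i$ be the alternating product $tst\cdots$ of length $i$. Conjugation by $ts$ permutes $t$, $s$,
$\cj{t}{s}$ cyclically, so $\cj{g_i}{s}$ and $\cj{g_i}{t}$ are horizontal for all $i\ge0$. By (1) in the
frame $\cj{g_i}{S}$, the elements $\cj{g_i}{u}$ and $\cj{g_i}{z_\beta}$ are vertical. They commute, so
they have a common direction $\lambda_i$. Now $g_{i+1}$ is $g_is$ or $g_it$, while $s$ commutes with
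$u$ and $t$ commutes with $z_\beta$. Hence $\lambda_{i+1}=\lambda_i$.

Since $g_{6N}=z_\alpha^N\in U$, we get
$\lambda_0=\lambda_{6N}=\bar z_\alpha\lambda_0\bar z_\alpha^{-1}$. A maximal cyclic subgroup of a free
group is its own normalizer. So $[\alpha]=\lambda_0=[\beta]$, contrary to (1).
\end{proof}

\begin{lemma}\label{four}
Let $D=\{a,b,c,d\}$ be a tube of type $D_4$ with central vertex $b$. If $a,b$ are vertical and $c,d$
are horizontal, then $\cj{d^{-1}c}{b}$ is vertical.
\end{lemma}

\begin{proof}
By Lemma \ref{two}(1), $D$ is large. In $\NN(D)$, the link of the edge joining $\{c\}$ and $\{d\}$
consists of $\{a\}$ and $Y=\{b,c,d\}$. So $Y$ is vertical and $[Y]\ne[a]$. By Lemma \ref{two}(2), the
element $e=\cj{c}{b}$ is horizontal. From now on we work in the frame $\cj{c}{S}$. There
$D=\{a,e,c,d\}$ and $Y=\{e,c,d\}$, and we still have $[Y]\ne[a]$. Put $\alpha=\{e,d\}$ and
$X=\{a,e,d\}$.

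Suppose first that $\alpha$ is vertical. Then $[\alpha]=[Y]\ne[a]$, so $X$ is large. Apply Lemma
\ref{three}(2) with $(s,t,u)=(d,e,a)$. As $d$ is horizontal, the element
$\cj{e}{d}=\cj{d^{-1}}{e}=\cj{d^{-1}c}{b}$ is vertical, as required.

It remains to show that $\alpha$ cannot be horizontal. Suppose that it is. The link of the edge
joining $\{d\}$ and $\alpha$ consists of $X$ and $Y$, so these two tubes are vertical and
$[X]\ne[Y]$. Since $G_\alpha\subset G_X\cap G_Y$, every element of $G_\alpha$ is horizontal.

Let $g\in G_\alpha$. The elements $\cj{g}{a}\in G_X$ and $\cj{g}{c}\in G_Y$ commute, so they are not
both vertical. They are not both horizontal either, because $\{a\},\{c\},\{d\}$ span a maximal simplex
of $\NN(D)$ and $\cj{g}{d}$ is horizontal. So exactly one of them is vertical. Define
$\epsilon(g)\in\Z/2\Z$ to be $0$ if it is $\cj{g}{a}$, and $1$ if it is $\cj{g}{c}$.

As $d$ commutes with $a$ and $c$, we have $\epsilon(gd)=\epsilon(g)$. As $\cj{g}{e}$ is horizontal,
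Lemma \ref{two}(2) shows that $\cj{g}{a}$ and $\cj{ge}{a}$ are not both vertical, and the same holds for
$\cj{g}{c}$ and $\cj{ge}{c}$. Hence $\epsilon(ge)=\epsilon(g)+1$. This gives
$\epsilon(ede)\ne\epsilon(ded)$, although $ede=ded$.
\end{proof}

\begin{lemma}\label{exists}
If all edges of $\Gamma$ have odd labels, then some frame has two adjacent vertical generators.
\end{lemma}

\begin{proof}
Among the large tubes of all frames, choose one, $X$, of least cardinality. Clearly $|X|\ge2$. By Lemma
\ref{two}(1), it suffices to exclude $|X|\ge3$.

By Proposition \ref{key}, $X$ contains a vertical tube $Y$. The restriction of $\varphi$ to $G_Y\cap U$
takes values in $[Y]\cong\Z$. Lemma \ref{average} gives a homomorphism $\tilde\chi:G_Y\to\Q$, and
$\tilde\chi(z_Y)\ne0$ because $z_Y$ is vertical and central in $G_Y$. So $\tilde\chi(s)\ne0$ for some
$s\in Y$, and some $G_Y$-conjugate of $s$ is vertical.

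Suppose that $|X|\ge3$, and let $t\in X$ be a vertex which is not a leaf of the tree $X$. The elements of
$X$ are conjugate in $G_X$, since the labels are odd. After a change of frame by an element of $G_X$, we
may therefore assume that $t$ is vertical. Every vertex of $\NN(X)$ is contained in a tube
$X\setminus\{r\}$, where $r$ is a leaf of $X$. This tube contains $t$, and it is small by the choice of
$X$. So every vertical vertex of $\NN(X)$ has direction $[t]$, contrary to Proposition \ref{key}.
\end{proof}

\begin{prop}\label{H3}
A tube of type $H_3$ is small.
\end{prop}

\begin{proof}
Suppose that $X=\{s,t,u\}$ is large, where $m_{st}=3$ and $m_{tu}=5$. Put $\alpha=\{s,t\}$ and
$\beta=\{t,u\}$.

\smallskip\noindent
{\it Case 1: some $G_X$-conjugate of $t$ is horizontal.} After a change of frame, $t$ is horizontal. By
Lemma \ref{three}(1), $\beta$ is small. Define $x_0=u$, $x_1=t$ and $x_{i+1}=\cj{x_i}{x_{i-1}}$. Then
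$x_{i+1}x_i=tu$ and $x_{i+2}=\cj{tu}{x_i}$ for all $i$. Since $(tu)^5=z_\beta$, we get $x_{i+10}=x_i$.

For each $i\ge1$ there is $g\in G_\beta$ such that $\cj{g}{t}=x_i$ and $\cj{g}{u}=x_{i-1}$. Indeed, $g=1$
works for $i=1$, and if $g$ works for $i$, then $gt\Delta_\beta$ works for $i+1$. In this frame
$x_{i+1}=\cj{gt}{u}$. By Lemma \ref{two}(1), no two consecutive terms are vertical. By Lemma
\ref{three}(2), if $x_i$ is horizontal, then exactly one of $x_{i-1},x_{i+1}$ is vertical. So any three
consecutive terms include exactly one vertical term, and $x_1,\dots,x_{30}$ include exactly ten. But the
sequence has period ten, so this number is a multiple of three. This is a contradiction.

\smallskip\noindent
{\it Case 2: all $G_X$-conjugates of $t$ are vertical.} These conjugates include those of $s$ and $u$. By
Lemma \ref{two}(1), all $G_X$-conjugates of $z_\alpha$ and $z_\beta$ are horizontal. The central element
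$\Delta_X$ of $G_X$ is horizontal as well. The elements $u'=\cj{\Delta_\alpha}{u}$ and
$s'=\cj{\Delta_\beta^{-1}}{s}$ commute with $t$, and we claim that
\begin{equation}\label{rel}
\Delta_X\,t^3=u'\,z_\alpha\,z_\beta\,s'\,.
\end{equation}
Let $e_s,e_t,e_u$ be the simple roots of $W_X$, and let $\gamma=2\cos(\pi/5)$. The words $t$, $stuts$ and
$ututstutu$ represent the reflections with roots
$$
e_t\,,\qquad \gamma e_s+\gamma e_t+e_u\,,\qquad e_s+\gamma^2e_t+\gamma^2e_u\,.
$$
These roots are pairwise orthogonal. So the concatenation of the three words represents $-\Id$, the
longest element of $W_X$. It has fifteen letters, hence it is reduced and spells $\Delta_X$. Moreover
$stuts=t^{-1}u'z_\alpha t^{-1}$ and $ututstutu=t^{-1}z_\beta s't^{-1}$ in $G$. This proves (\ref{rel}).

Let $\|\cdot\|$ be the cyclically reduced length with respect to a basis of $F$. The number $\|\bar a\|$
is unchanged when $a$ is conjugated by an element of $U$, so it takes finitely many values on the
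$G_X$-conjugates of $t$. Change the frame so that the maximum is attained at $t$. Let $C$ be the
centralizer of $t$ in $G_X$, and let $c$ generate $[t]$. There is a homomorphism $\chi:C\cap U\to\Z$ such
that $\varphi(v)=c^{\chi(v)}$, and $|\chi(a^N)|=\|\bar a\|/\|c\|$ for $a\in C$. The homomorphism
$\tilde\chi:C\to\Q$ of Lemma \ref{average} vanishes on $\Delta_X$, $z_\alpha$ and $z_\beta$, and
$\tilde\chi(t)=\chi(t^N)\ne0$. By maximality, $|\tilde\chi(u')|$ and $|\tilde\chi(s')|$ are at most
$|\tilde\chi(t)|$. Now (\ref{rel}) gives $3|\tilde\chi(t)|\le2|\tilde\chi(t)|$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{obstruction}]
Suppose that $\Gamma$ has type $E$ or $H$. By Lemma \ref{exists}, some frame has an edge with two
vertical ends. If two edges form a tube $X$ of type $A_3$, then conjugation by $\Delta_X$ exchanges them.
So the edge can be moved within such a tube by a change of frame.

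If $\Gamma$ is $H_3$ or $H_4$, we can thus assume that the edge lies in the tube of type $H_3$. That tube
is then large, contrary to Proposition \ref{H3}.

Let $\Gamma$ be $E_6$, $E_7$ or $E_8$. It contains a path $s_1,s_3,s_4,s_5,s_6$ and a further vertex
$s_2$ adjacent to $s_4$. We first prove the following, in any frame.

\smallskip\noindent
{\it Claim. If $s_3$ and $s_4$ are vertical, then one of $s_2$, $s_5$, $\cj{s_6}{s_5}$ is vertical.}

\smallskip
Suppose that these three elements are horizontal. The tube $\{s_3,s_4\}$ is large, and $s_6$ commutes
with $s_3$ and $s_4$, so $s_6$ is horizontal too. Lemma \ref{four}, with $(a,b,c,d)=(s_3,s_4,s_5,s_2)$,
shows that
$$
y=\cj{s_2^{-1}s_5}{s_4}=\cj{s_2^{-1}s_4^{-1}}{s_5}
$$
is vertical. Conjugation by $s_6$ fixes $s_2,s_3,s_4$, so the same lemma applies in the frame
$\cj{s_6}{S}$ and shows that $\cj{s_6}{y}$ is vertical. But $y$ and $s_6$ are adjacent generators in the
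frame $\cj{s_2^{-1}s_4^{-1}}{S}$. This contradicts Lemma \ref{two}(2) and proves the claim.

\smallskip
By the first paragraph, there is a frame in which $s_3$ and $s_4$ are vertical. By the claim, after
conjugating the frame by $s_6$ if necessary, $s_j$ is also vertical for some $j\in\{2,5\}$. The tube
$X=\{s_1,s_3,s_4,s_j\}$ has type $A_4$, and conjugation by $\Delta_X$ reverses it. So there is a frame in
which $s_1$, $s_3$ and $s_4$ are all vertical. In this frame $\{s_1,s_3\}$ is large. The elements $s_2$,
$s_5$ and $\cj{s_6}{s_5}$ commute with $s_1$ and $s_3$, so they are all horizontal. This contradicts the
claim.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Centers in non-spherical type}

\begin{prop}\label{center}
Let $H$ be the Artin group of a connected Coxeter graph $\Omega$ which is not of spherical type. Then
$Z(H)\subset[H,H]$.
\end{prop}

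\begin{proof}
If $\Omega$ is affine, then $Z(H)=\{1\}$ by a theorem of McCammond and Sulway \cite{MS}. Assume that
$\Omega$ is not affine, and let $S$ be its vertex set.

Let $x=(x_s)_{s\in S}$ be a family of positive real numbers such that $x_s=x_t$ whenever $m_{st}$ is odd.
Define a symmetric matrix $B(x)=(b_{st})$ by $b_{ss}=x_s+x_s^{-1}$, by $b_{st}=0$ if $m_{st}=2$, and by
$$
b_{st}=-\Big(\frac{x_s}{x_t}+\frac{x_t}{x_s}+2\cos\frac{2\pi}{m_{st}}\Big)^{1/2}<0
\qquad\text{if }3\le m_{st}\le\infty\,.
$$
For $x={\bf 1}=(1,\dots,1)$ this is twice the matrix of the canonical bilinear form of $\Omega$. As
$\Omega$ is neither spherical nor affine, $B({\bf 1})$ has a negative eigenvalue (see \cite{Hum}, Chapters
2 and 6).

Let $(e_s)$ be the standard basis of $\R^S$, and put $\rho(s)e_t=e_t-x_sb_{st}e_s$. Then
$\det\rho(s)=-x_s^2$. We check that $\rho$ is a representation of $H$. The relation for $m_{st}=2$ is clear,
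so let $3\le m=m_{st}<\infty$ and $\theta=2\pi/m$. Since $b_{ss}b_{tt}-b_{st}^2>0$, the plane spanned by
$e_s,e_t$ has a complement fixed pointwise by $\rho(s)$ and $\rho(t)$. Let $J,K$ be the restrictions of
$\rho(s),\rho(t)$ to this plane. Both $JK$ and $KJ$ have eigenvalues $x_sx_te^{\pm i\theta}$. If $m$ is
even, their $(m/2)$-th powers are therefore the same scalar. If $m=2k+1$, put $q=x_s^2=x_t^2$. A direct
computation gives $JKJ-KJK=q(1+2\cos\theta)(J-K)$. Reducing $(JK)^k$ and $(KJ)^k$ by the Cayley--Hamilton
theorem, we get
$$
\sin\theta\,\big((JK)^kJ-(KJ)^kK\big)=q^k\big(\sin k\theta+\sin(k+1)\theta\big)(J-K)=0\,.
$$

Let $z\in Z(H)$, and let $d_s$ be the exponent sum of $s$ in a word representing $z$. The map $\rho(z)$
preserves the image $\R e_s$ of $\rho(s)-\Id$, so it is diagonal. Since $b_{st}\ne0$ on every edge and
$\Omega$ is connected, it is a scalar. If $B(x)$ is singular, its kernel is fixed pointwise by $H$, so
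$\rho(z)=\Id$. Taking determinants, we obtain $\prod_sx_s^{d_s}=1$ whenever $B(x)$ is singular.

For $x$ close to ${\bf 1}$, the matrix $B(x)$ has a negative eigenvalue. The off-diagonal entries of
$B(rx)$ do not depend on $r>0$, so $B(rx)$ is positive definite for large $r$. Hence $B(rx)$ is singular for
some $r>1$, and $r^{\sum d_s}\prod_sx_s^{d_s}=1$. Taking $x={\bf 1}$ gives $\sum d_s=0$. It follows that
$\prod_sx_s^{d_s}=1$ for all admissible $x$ close to ${\bf 1}$. So the $d_s$ have sum zero on each class of
generators connected by odd labels. This means that $z\in[H,H]$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Proof of the main theorems}

\begin{proof}[Proof of Theorem \ref{fibred}]
The groups outside types $E$ and $H$ are fibred by Propositions \ref{ABD} and \ref{F4}. Conversely, a
homomorphism onto a non-abelian free group kills the center of its domain. So a fibred group admits a
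homomorphism satisfying (\ref{hyp}), and Theorem \ref{obstruction} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The condition is sufficient by Theorem \ref{known}(1) and (2). To prove that it is necessary, we may assume
by Theorem \ref{known}(1) that $\Gamma$ and $\Omega$ are connected with the same number $n$ of vertices.
There is nothing to prove if $n\le2$. For $n\ge3$, Theorem \ref{known}(2) and (3) leave only the pairs
$(D_6,E_6)$, $(D_7,E_7)$, $(D_8,E_8)$ and $(F_4,H_4)$. In each of them, by Theorem \ref{fibred}, the first
group is fibred and the second is not. By Proposition \ref{inv}, they are not commensurable.
\end{proof}

\begin{proof}[Proof of Corollary \ref{poly}]
Suppose that $U=U_0\supset U_1\supset\dots\supset U_n=\{1\}$ is such a series, where $U$ has finite index in
$G$. Then $\cd(U_i)\le n-i$. Let $c$ generate $Z(G)\cap U$. If $c\in U_1$, the projection $U\to U/U_1$
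satisfies (\ref{hyp}). Otherwise the free group $U/U_1$ has non-trivial center, so it is infinite cyclic,
and $U_1\times\langle c\rangle$ has finite index in $G$. The projection
$U_1\times\langle c\rangle\to U_1/U_2$ has kernel $U_2\times\langle c\rangle$, so it satisfies (\ref{hyp}).
Both cases contradict Theorem \ref{obstruction}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{iso}]
By \cite{Par}, Theorem 1.1, it suffices to show that $\Omega$ is of spherical type. Suppose that one of its
components is not. Then the Artin group $G$ of $\Gamma$ splits as $H\times K$, where $H$ is isomorphic to
the Artin group of that component.

Let $G_1,\dots,G_p$ be the Artin groups of the components of $\Gamma$. Each $Z(G_j)$ is generated by a
non-empty positive word, so $Z(G)\cap[G,G]=\{1\}$. By Proposition \ref{center}, it follows that
$Z(H)=\{1\}$. Thus $Z(G)\subset K$, and $H$ is non-abelian.

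Choose $j$ such that the projection of $H$ to $G_j$ is non-abelian. By Theorem \ref{paris}(2), the
projection of $K$ to $G_j$ lies in $Z(G_j)$. Let $\pi$ be the product of the standard generators of $G_j$.
A non-trivial power of $\pi$ lies in $Z(G)\subset K$, and $G/K\cong H$ is torsion free because $H\subset G$.
So $\pi\in K$, and therefore $\pi\in Z(G_j)$. This is impossible, since $G_j$ has at least two standard
generators.
\end{proof}

\noindent
{\bf Remark.} In contrast with Theorem \ref{iso}, both graphs must be of spherical type in Theorem
\ref{main}. Let $\Omega$ consist of an edge labelled $\infty$ and an isolated vertex. Its Artin group is the
product of $\Z$ and a free group of rank two, so it is isomorphic to the pure Artin group of type $A_2$.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\end{document}
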